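\documentclass[reqno,12pt]{amsart}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}

\usepackage{amssymb,enumerate}

\newcommand\cb{{\mathrm{cb}}}
\newcommand\Cpx{{\mathbf C}}
\newcommand\Dab{{\Delta^{\mathrm{ab}}}}
\newcommand\Dfac{{\Delta^{\mathrm{fac}}}}
\newcommand\eps{\varepsilon}
\newcommand\Fb{{\mathbf F}}
\newcommand\Hc{{\mathcal{H}}}
\newcommand\id{{\mathrm{id}}}
\newcommand\Ints{{\mathbf Z}}
\newcommand\Kc{{\mathcal{K}}}
\newcommand\lspan{\mathrm{span}\,}
\newcommand\Mcal{{\mathcal{M}}}
\newcommand\Nats{{\mathbf N}}
\newcommand\Nc{{\mathcal{N}}}
\newcommand\Qc{{\mathcal{Q}}}
\newcommand\vt{\mathbin{\overline\otimes}}

\begin{document}

\title[Rigid amalgamated free products]{Relative property (T) in amalgamated free products
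of free group factors over maximal amenable subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Every diffuse hyperfinite tracial von Neumann algebra $D$ embeds as a maximal amenable subalgebra of
$L(\Fb_\infty)$ in such a way that $D$ has relative property~(T) in $L(\Fb_\infty)*_DL(\Fb_\infty)$.
The resulting II$_1$--factors are strongly solid, biexact and Connes embeddable, but they have
neither the Haagerup property nor the weak$^*$ operator approximation property, and their
fundamental groups are countable.
For each $D$ we obtain a continuum of them, and no separable II$_1$--factor contains more than countably many.
The construction uses quantum expanders in place of groups with relative property~(T).
\end{abstract}

\maketitle

\section{Introduction}

Since Popa used amalgamated free products to construct subfactors~\cite{Po93}, much effort has gone into
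identifying the von Neumann algebras that this construction produces.
The answer has very often been a free group factor.
Dykema~\cite{D11} showed that amalgamation of a II$_1$--factor over a finite dimensional subalgebra reduces to free products
over the scalars and rescalings. He deduced that a natural class of algebras, built from hyperfinite algebras and interpolated free group
factors, is closed under amalgamation over finite dimensional subalgebras.
The interpolated free group factors have now been shown to be isomorphic to each other~\cite{OAI}.
What remains of the identification problem is the question, mentioned by Dykema and Ricard (see~\cite[\S1]{GW}),
of when an amalgamated free product of free group factors is a free group factor at all.

This paper is about the doubles
\begin{equation}\label{eq:double}
\Mcal=P*_DP,\qquad P=L(\Fb_\infty),
\end{equation}
where $D$ is diffuse and hyperfinite.
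If $D$ lies in a larger amenable subalgebra of $P$, then $\Mcal$ can fail to be solid.
The case of interest is therefore that of a maximal amenable $D$, which is the analogue of
amalgamating free groups over a maximal cyclic subgroup.
In this case $\Mcal$ is always a strongly solid, biexact, Connes embeddable II$_1$--factor (Proposition~\ref{prop:old}).
When $D$ does come from a maximal cyclic subgroup of a free group, Shlyakhtenko~\cite{Sh} and Grabowski and Wirth~\cite{GW}
have proved that the double is a free group factor.
In fact, by~\cite[Corollary~1.7]{GW}, failure of solidity is the only obstruction for cyclic amalgams of free groups.

We show that for general maximal amenable subalgebras the double can instead be rigid.
The main result (Theorem~\ref{thm:main}) produces maximal amenable subalgebras $D\subseteq P$,
which may be masas or hyperfinite II$_1$--factors, that have relative property~(T) in the algebra~\eqref{eq:double}.
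The same estimate shows that $\Mcal$ fails the weak$^*$ operator approximation property, and that the doubles
obtained by varying the embedding do not all fit into one separable factor.
In contrast, the doubles of $P$ over finite dimensional subalgebras are all isomorphic to~$P$.

As an application, we treat every diffuse hyperfinite $D$ (Theorem~\ref{thm:general}).
For each such $D$ we get continuum many factors~\eqref{eq:double}, no two of them stably isomorphic,
with $D$ maximal amenable and with countable fundamental group.
None of them embeds into a free group factor.

The classical example of rigidity in an amalgam of amenable algebras is $L(\Ints^2\rtimes SL_2(\Ints))$; see~\cite{Po06}.
There the rigid subalgebra is regular, whereas ours is mixing.
That no separable II$_1$--factor contains all others was proved by Ozawa~\cite{Oz04} using property~(T) groups, and exact groups
whose factors fail the weak$^*$ operator approximation property were found by Lafforgue and de~la~Salle~\cite{LS11} among higher rank lattices.
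Our proof borrows from Enflo~\cite{En73} the idea of a Cauchy sequence of local traces;
a related Cauchy argument is central to~\cite{LS11}.
We construct $D$ inductively, in the tradition of~\cite{Po19}, and at each step we encode a quantum expander~\cite{Ha07}
in the position of the next finite dimensional piece of $D$.
As a result, a vector in a bimodule that commutes with one matrix algebra, and almost commutes with the flip of the double,
is forced to almost commute with a much larger matrix algebra. The errors are summable, so this can be repeated indefinitely.
Maximal amenability is proved by Powers' averaging argument~\cite{Pw75}, used in the spirit of Boutonnet and Carderi~\cite{BC15}.

\section{Amalgamated free product of a factor with itself over a rigid subalgebra}

By a tracial algebra we mean a von Neumann algebra with separable predual and a specified faithful, normal, tracial state, always denoted $\tau$.
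Inclusions are unital and trace--preserving, $E_A$ is the trace--preserving conditional expectation onto $A$, and $B\ominus A=B\cap\ker E_A$.
Amalgamated free products are taken with respect to these expectations.
A matrix algebra is a finite dimensional factor, and $R$ is the hyperfinite II$_1$--factor.

A {\em deformation} of $\Mcal$ is a sequence of normal completely positive maps $\phi:\Mcal\to\Mcal$, with
$\phi(1)\le1$ and $\tau\circ\phi\le\tau$, that converges to the identity pointwise in $\|\cdot\|_2$.
A subalgebra $D\subseteq\Mcal$ has {\em relative property~(T)} if every deformation of $\Mcal$
converges uniformly on the unitaries of $D$; see~\cite[\S4]{Po06}.
The algebra $\Mcal$ has the {\em weak$^*$ operator approximation property} (W$^*$OAP) if there is a net of normal finite rank maps
$\phi_i:\Mcal\to\Mcal$ such that $\phi_i\otimes\id\to\id$ pointwise weak$^*$ on $\Mcal\vt B(\ell^2)$; see~\cite{HK94}.
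This property is weaker than the weak$^*$ completely bounded approximation property. It passes from $\Mcal$ to $M_2(\Mcal)$, to corners,
and to von Neumann subalgebras.

\begin{thm}\label{thm:main}
Let $P=Q_0*Q_1*Q_2*\cdots$ be a free product of infinitely many II$_1$--factors, for example $P=L(\Fb_\infty)$.
Let $D$ be one of the algebras
\[
R,\qquad L^\infty([0,1])\vt R,\qquad L^\infty([0,1])\otimes M_m(\Cpx)\quad(m\ge1).
\]
Then there are subalgebras $D^\eps\subseteq P$, indexed by $\eps\in\{1,-1\}^\Nats$ and isomorphic to $D$,
such that the following hold for $\Mcal^\eps=P*_{D^\eps}P$.
\begin{enumerate}[(a)]
\item $D^\eps$ is maximal amenable in $P$.
\item $D^\eps\subseteq\Mcal^\eps$ has relative property~(T).
\item $\Mcal^\eps$ does not have the W$^*$OAP.
\item A given II$_1$--factor with separable predual contains a copy of $\Mcal^\eps$ for at most countably many $\eps$.
\end{enumerate}
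\end{thm}

We first set up one step of the construction and prove four lemmas about it.

\begin{notation}\label{not:av}
If $F$ is a matrix subalgebra of both $\Nc$ and $\Nc'$ and $\phi:\Nc\to\Nc'$ is completely bounded, let
\[
\phi^F(x)=\iint u^*\phi(uxv)v^*\,du\,dv,
\]
where the integrals are over the unitary group of $F$.
Then $\phi^F$ is $F$--bimodular and $\|\phi^F\|_\cb\le\|\phi\|_\cb$.
In terms of matrix units,
\[
\phi^F(x)=(\dim F)^{-1}\sum_{a,b,c,d} f_{ba}\phi(f_{ab}xf_{cd})f_{dc}\,.
\]
Hence $\phi^{F\otimes B}=(\phi^F)^B$ for commuting matrix algebras $F$ and $B$.

In a Hilbert bimodule, $[A]$ denotes the orthogonal projection onto the $A$--central vectors.
For finite dimensional $A$, we have $[A]\xi=\int u\xi u^*\,du$.
\end{notation}

\begin{notation}\label{not:step}
Fix $r\in\Nats$. Put $L=2\cdot4^r$, $\lambda=(0.9)^r$ and $n=L^2$, and fix a prime $p>n$.

{\em The expander.}
By Hastings~\cite{Ha07}, every sufficiently large matrix algebra $B$ contains four unitaries
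such that the average of the four conjugations has norm at most $0.9$ on $L^2(B)\ominus\Cpx$.
(Any constant greater than $\sqrt3/2$ is allowed.)
List each word of length $r$ in these unitaries twice. We get unitaries $v_0,\ldots,v_{L-1}\in B$ with $v_{2c}=v_{2c+1}$.
Every Hilbert $B$--bimodule is a multiple of $L^2(B)$, so
\begin{equation}\label{eq:exp}
\Big\|\frac1L\sum_bv_b^*\xi v_b-[B]\xi\Big\|\le\lambda\|\xi\|
\end{equation}
for every vector $\xi$ in such a bimodule.
It is essential that $L$ does not depend on the size of $B$.

{\em The algebra $K$.}
Let $K=M_n(\Cpx)\otimes M_p(\Cpx)\otimes M_p(\Cpx)$.
Let $(e_{il})_{0\le i,l<n}$ be matrix units in the first tensor factor,
let $X$ and $Z$ be the shift and clock unitaries of order $p$ in the second, and let $X'$ be the shift in the third.
Let $Y$ be the unitary that equals $e^{2\pi\sqrt{-1}k^2/p}$ where $X$ equals $e^{2\pi\sqrt{-1}k/p}$.
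By the evaluation of quadratic Gauss sums, if $p$ does not divide $c$ then
\begin{equation}\label{eq:Gauss}
Y^c=\sum_{k=0}^{p-1}y_kX^k\qquad\text{with }|y_k|^2=1/p\text{ for all }k.
\end{equation}
With $\omega=e^{2\pi\sqrt{-1}/n}$, put
\[
T=\sum_i\omega^ie_{ii}\,,\qquad q_\alpha=\frac1n\sum_{i,l}\omega^{\alpha(i-l)}e_{il}Y^{i-l}\quad(\alpha\in\Ints/n).
\]
The $q_\alpha$ are projections of trace $1/n$ with sum $1$, and $Tq_\alpha T^*=q_{\alpha+1}$.
We write $\alpha=aL+b$ with $0\le a,b<L$, and put $r_a=\sum_bq_{aL+b}$.
Let $\Dab$ be the abelian algebra generated by $T$ and $Z$. Let $\Dfac\cong M_{np}(\Cpx)$ be generated by the $e_{il}$, $Z$ and $XX'$.
Then $\Dab\subseteq\Dfac$, and
\begin{equation}\label{eq:Xperp}
X^k\perp\Dfac\qquad(0<k<p).
\end{equation}

{\em The unitaries $W_{\pm1}$.}
Suppose $F$ is a matrix algebra containing $K$, and $C$ is a II$_1$--factor containing $B$.
Choose a Haar unitary $w\in B'\cap C$ and let $g_a=w^{2^a}$ for $0\le a<L$.
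The elements $g_{a'}g_a^*$ with $a\ne a'$ are orthonormal and have trace zero.
In $F\otimes C$, put
\[
h_{aL+b}=g_av_b\,,\qquad W_\kappa=\sum_\alpha\kappa^\alpha q_\alpha h_\alpha\quad(\kappa=\pm1),\qquad F^+=W_\kappa(F\otimes B)W_\kappa^*\,.
\]
Each $W_\kappa$ is unitary. The matrix algebra $F^+$ does not depend on $\kappa$, since $W_1^*W_{-1}\in F$.
\end{notation}

In the next two lemmas, $\Nc$ and $\Nc'$ are tracial algebras that both contain $F\otimes C$.

\begin{lemma}\label{lem:exp}
Let $\chi:\Nc\to\Nc'$ be completely contractive and let
\[
\bar\chi(x)=L^{-2}\sum_{b,c}v_b^*\chi(v_bxv_c^*)v_c\,.
\]
Then $|\tau(\bar\chi(x)y)-\tau(\chi^B(x)y)|\le2\lambda$ for all contractions $x\in\Nc$ and $y\in\Nc'$.
\end{lemma}
\begin{proof}
By the factorization theorem for completely bounded maps~\cite[Appendix~B]{BO08}, we have $\chi=S^*\pi(\cdot)V$ for a unital
$*$--representation $\pi$ on a Hilbert space $\Kc$ and contractions $S,V:L^2(\Nc')\to\Kc$.
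Average the trace vector state on $B(L^2(\Nc'))$ over the unitary group of $B$. This gives a $B$--central state $\rho$ extending $\tau$.
Give $B(L^2(\Nc'),\Kc)$ the seminorm $\|V\|_\rho=\rho(V^*V)^{1/2}$.
Since $\rho$ is $B$--central, the completion is a Hilbert $B$--bimodule.
Put
\[
V_1=\frac1L\sum_b\pi(v_b^*)Vv_b\,,\qquad V_2=\int\pi(u^*)Vu\,du,
\]
and define $S_1$ and $S_2$ likewise.
These are contractions, and by~\eqref{eq:exp} we have $\|V_1-V_2\|_\rho\le\lambda$ and $\|S_1-S_2\|_\rho\le\lambda$.
All four operators $S_i^*\pi(x)V_l$ lie in $\Nc'$, and
$\bar\chi(x)=S_1^*\pi(x)V_1$, $\chi^B(x)=S_2^*\pi(x)V_2$.
The difference to be estimated is therefore
\[
\rho\big(yS_1^*\pi(x)(V_1-V_2)\big)+\rho\big((S_1-S_2)^*\pi(x)V_2y\big).
\]
By the Cauchy--Schwarz inequality, each term has modulus at most $\lambda$.
\end{proof}

The next lemma is the main estimate.

\begin{lemma}\label{lem:step}
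Let $\kappa,\kappa'\in\{1,-1\}$, and write $W=W_\kappa$ and $W'=W_{\kappa'}$.
Suppose $s\in\Nc$ and $s'\in\Nc'$ are unitaries commuting with $W\Dab W^*$ and $W'\Dab W'^*$, respectively.
Put
\[
u=W'XW'^*,\qquad\sigma=\Big\|\frac1p\sum_{k=0}^{p-1}u^{-k}s'u^k\Big\|_2\,.
\]
Let $\phi:\Nc\to\Nc'$ be completely contractive and $F$--bimodular.
\begin{enumerate}[(i)]
\item If $\kappa=\kappa'$, then $|\tau(\phi(s)s')-\tau(\phi^{F^+}(s)s')|\le2\sigma+2\lambda$.
\item If $\kappa\ne\kappa'$, then $|\tau(\phi(s)s')|\le2\sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t=W^*sW$, $t'=W'^*s'W'$ and $\psi(x)=W'^*\phi(WxW^*)W'$. Then $t$ and $t'$ commute with $\Dab$, and
$\tau(\phi(s)s')=\tau(\psi(t)t')$.
By bimodularity,
\begin{equation}\label{eq:psi}
\psi(x)=\sum_{\alpha,\beta}q_\alpha\phi_{\alpha\beta}(x)q_\beta\,,\qquad
\phi_{\alpha\beta}(x)=(\kappa\kappa')^{\alpha+\beta}h_\alpha^*\phi(h_\alpha xh_\beta^*)h_\beta\,.
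\end{equation}
The maps $\phi_{\alpha\beta}$ are $F$--bimodular, so $c_{\alpha\beta}=\phi_{\alpha\beta}(t)$ commutes with $\Dab$.
Let $\bar\phi=n^{-2}\sum_{\alpha,\beta}\phi_{\alpha\beta}$. We claim that
\begin{equation}\label{eq:claim}
|\tau(\psi(t)t')-\tau(\bar\phi(t)t')|\le2\sigma.
\end{equation}

Expand $q_\alpha$ and $q_\beta$. Since $c_{\alpha\beta}$ and $t'$ commute with all the $e_{ii}$, we get
\begin{equation}\label{eq:expand}
\tau(\psi(t)t')=\frac1{n^2}\sum_{\alpha,\beta}\sum_{i,l}\omega^{(\alpha-\beta)(i-l)}
\tau\big(Y^{i-l}e_{il}c_{\alpha\beta}e_{li}Y^{l-i}t'\big).
\end{equation}
The terms with $i=l$ add up to $\tau(\bar\phi(t)t')$.
Suppose $i\ne l$ and put $c=e_{il}c_{\alpha\beta}e_{li}$.
Both $c$ and $t'$ commute with $Z$, so conjugating by $Z$ shows that $\tau(X^kcX^{-k'}t')=0$ unless $k\equiv k'$ modulo $p$.
As $0<|i-l|<p$, equation~\eqref{eq:Gauss} gives
\[
\tau(Y^{i-l}cY^{l-i}t')=\tau(ct_0),\qquad\text{where }t_0=\frac1p\sum_kX^{-k}t'X^k.
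\]
Thus
\begin{equation}\label{eq:rem}
\tau(\psi(t)t')-\tau(\bar\phi(t)t')=\frac1{n^2}\sum_{\alpha,\beta}\sum_{i\ne l}\omega^{(\alpha-\beta)(i-l)}\tau(e_{il}c_{\alpha\beta}e_{li}t_0).
\end{equation}
Let $\tilde\psi$ be defined like $\psi$, but with $Y$ replaced by $1$ in the definition of the $q_\alpha$.
It is again a contraction, and it satisfies~\eqref{eq:psi} with the new projections and the same maps $\phi_{\alpha\beta}$.
Since $t_0$ commutes with the $e_{ii}$, the expansion~\eqref{eq:expand} applies to $\tilde\psi$ and $t_0$, with $Y$ replaced by $1$.
It shows that the right hand side of~\eqref{eq:rem} equals
$\tau(\tilde\psi(t)t_0)-\tau(\bar\phi(t)t_0)$.
As $\|t_0\|_2=\sigma$, this proves~\eqref{eq:claim}.

If $\kappa\ne\kappa'$, then $\bar\phi=0$, because $h_\alpha=h_{\alpha+1}$ for even $\alpha$. This proves~(ii).

If $\kappa=\kappa'$, then $\bar\phi$ is the map $\bar\chi$ of Lemma~\ref{lem:exp} for
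\[
\chi(x)=L^{-2}\sum_{a,a'}g_a^*\phi(g_axg_{a'}^*)g_{a'}\,.
\]
From~\eqref{eq:psi} and $\tau(q_\alpha)=1/n$ we get $\psi^F=\bar\phi$, whence $\psi^{F\otimes B}=\bar\chi^B=\chi^B$.
Therefore
\[
\tau(\phi^{F^+}(s)s')=\tau(\psi^{F\otimes B}(t)t')=\tau(\chi^B(t)t').
\]
Now~(i) follows from~\eqref{eq:claim} and Lemma~\ref{lem:exp}.
\end{proof}

\begin{lemma}\label{lem:central}
Let $W=W_\kappa$, and let $A$ be a $*$--subalgebra of $F$ containing $T$.
If $\xi$ is an $F$--central vector in a Hilbert bimodule over $F\otimes C$, then
\[
\big\|[WAW^*]\xi-[F^+]\xi\big\|\le\lambda\|\xi\|.
\]
\end{lemma}
\begin{proof}
Let $\eta=W^*\xi W=\sum_\alpha q_\alpha h_\alpha^*\xi h_\alpha$. We must estimate $[A]\eta-[F\otimes B]\eta$.
The vectors $h_\alpha^*\xi h_\alpha$ are $F$--central. Hence the average of $T^k\eta T^{-k}$ over $k\in\Ints/n$ is
\[
\bar\eta=\frac1n\sum_\alpha h_\alpha^*\xi h_\alpha=\frac1L\sum_bv_b^*\zeta v_b\,,\qquad\text{where }\zeta=\frac1L\sum_ag_a^*\xi g_a\,.
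\]
Since $\bar\eta$ is $F$--central, we have $[A]\eta=\bar\eta$ and $[F\otimes B]\eta=[B]\bar\eta=[B]\zeta$.
Now apply~\eqref{eq:exp}.
\end{proof}

\begin{lemma}\label{lem:pinch}
Let $A$ be a $*$--subalgebra of $F$ commuting with $K$.
For $y\in F\ominus A$,
\[
\int\Big\|\sum_a(Vr_aV^*)\,y\,(Vr_aV^*)\Big\|_2^2\,dV\le\frac{\|y\|_2^2}L\,,
\]
where $V$ runs over the unitary group of $A'\cap F$.
\end{lemma}
\begin{proof}
For each $V$, the map applied to $y$ is an orthogonal projection on $L^2(F)$. Let $G$ be the average of these projections,
so that the integral is $\langle Gy,y\rangle$.
Let $z_k$ be the minimal central projections of $A$. Then $z_kFz_k=Az_k\otimes M_{d_k}(\Cpx)$, the $Vz_k$ are independent Haar
distributed unitaries in the $M_{d_k}(\Cpx)$, and $r_az_k\in M_{d_k}(\Cpx)$ has rank $d_k/L$.
By independence, $G=1/L$ on $z_kFz_l$ when $k\ne l$.
On $z_kFz_k$ we have $G=\id\otimes G_k$, where $G_k$ commutes with unitary conjugations, fixes $1$ and has trace $d_k^2/L$.
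So on matrices of trace zero, $G_k$ is the scalar $(d_k^2/L-1)/(d_k^2-1)\le1/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\delta_j=2^{-j-4}$. For each $j\ge1$, choose parameters $L_j$, $\lambda_j$, $n_j$, $p_j$ as in Notation~\ref{not:step} such that
\begin{equation}\label{eq:param}
\lambda_j\le\delta_j\,,\qquad(j+1)/L_j\le\delta_j^2/2.
\end{equation}
Let $K_j$ be the corresponding matrix algebra, and let $\Delta_j\subseteq K_j$ be $\Dab$ or $\Dfac$.
We make these choices, and choose $m$, so that
\begin{equation}\label{eq:type}
D\cong M_m(\Cpx)\vt\Delta_1\vt\Delta_2\vt\cdots.
\end{equation}
Let $P_j=Q_0*\cdots*Q_{j-1}$, and fix a $\|\cdot\|_2$--dense sequence $(x_i)_{i\ge1}$ in the unit ball of $P$ with $x_i\in P_i$.

\smallskip
{\em The construction.}
Given $\eps$, we construct algebras $D_j\subseteq F_j\subseteq P_j$, where $F_j$ is a matrix algebra and
$D_j'\cap F_j$ contains a copy of $K_j$, and unitaries $u_{j-1}\in F_j$.
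These objects will depend only on $\eps_1,\ldots,\eps_{j-1}$.
Start with a copy $F_1$ of $M_m(\Cpx)\otimes K_1$ in $Q_0$, with $D_1=M_m(\Cpx)\otimes1$, and with $u_0=1$, $p_0=1$.

Suppose stage $j$ has been reached.
The algebra generated by $F_j$ and $Q_j$ is $F_j*Q_j$, which is a II$_1$--factor (see~\cite[Theorem~2.1]{D11}).
It equals $F_j\otimes C_j$, where $C_j$ is the relative commutant of $F_j$, and
\begin{equation}\label{eq:Pj}
P_{j+1}=P_j*Q_j=P_j*_{F_j}(F_j\otimes C_j).
\end{equation}
Choose a matrix algebra $B_j\subseteq C_j$ that contains a copy of $K_{j+1}$ and is large enough to contain the expander with parameters $L_j,\lambda_j$.
Choose the expander and the Haar unitary $w$.
For a copy of $K_j$ in $D_j'\cap F_j$, to be specified in a moment, let $W$ be the unitary $W_{\eps_j}\in F_j\otimes C_j$ of Notation~\ref{not:step}. Put
\[
F_{j+1}=W(F_j\otimes B_j)W^*,\qquad D_{j+1}=W(D_j\otimes\Delta_j)W^*,\qquad u_j=WXW^*.
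\]
As $W$ commutes with $D_j$, we have $D_{j+1}=D_j\otimes W\Delta_jW^*$.
Also, $D_{j+1}'\cap F_{j+1}$ contains $WB_jW^*$, and hence a copy of $K_{j+1}$.
Note that the $D_j$ increase, while the $F_j$ do not.

To specify the copy of $K_j$, let $x\in P_j$ and $y=E_{F_j}(x)-E_{D_j}(x)$, and put
\[
\Gamma_j(x)=\|E_{F_{j+1}}(x)-E_{D_j}(x)\|_2^2\,.
\]
By~\eqref{eq:Pj}, we have $E_{F_j\otimes C_j}(x)=E_{F_j}(x)$.
Also, $E_{B_j}(g_a^*g_{a'})=0$ when $a\ne a'$, and the elements $q_\alpha yq_\beta$ are mutually orthogonal. Hence
\[
\Gamma_j(x)=\|E_{F_j\otimes B_j}(W^*yW)\|_2^2=\Big\|\sum_ar_ayr_a\Big\|_2^2\,,
\]
which does not depend on $\eps_j$.
By Lemma~\ref{lem:pinch}, after conjugating $K_j$ by a suitable unitary in $D_j'\cap F_j$, we have
\begin{equation}\label{eq:Gamma}
\sum_{i=1}^j\Gamma_j(x_i)+\frac1{p_{j-1}}\sum_{k=0}^{p_{j-1}-1}\Gamma_j(u_{j-1}^k)\le\frac{j+1}{L_j}\le\frac{\delta_j^2}2\,.
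\end{equation}
We make all these choices without reference to $\eps_j$, which enters only as the sign in $W$.
This completes the recursion.

Let $D^\eps$ be the von Neumann algebra generated by the $D_j$. It is isomorphic to $D$ by~\eqref{eq:type}.
Until the proof of~(d), we mostly omit $\eps$ and write $D$ for $D^\eps$.
We will use two consequences of~\eqref{eq:Gamma}. The first is that, for each $i$,
\begin{equation}\label{eq:conv}
\lim_{j\to\infty}\|E_{F_j}(x_i)-E_D(x_i)\|_2=0.
\end{equation}
The second is
\begin{equation}\label{eq:sigma}
\frac1{p_j}\sum_{k=0}^{p_j-1}\|E_D(u_j^k)\|_2^2\le\delta_j^2\,.
\end{equation}
To prove it, note that~\eqref{eq:Pj} gives $E_{P_i}(F_{i+1})\subseteq F_i$, and so $E_{P_l}(D_i)\subseteq F_l$ for all $i\ge l$.
Thus $P_l\ominus F_l$ is orthogonal to $D$, and $\|E_D(x)\|_2\le\|E_{F_l}(x)\|_2$ for $x\in P_l$.
For $0<k<p_j$, we have $E_{D_{j+1}}(u_j^k)=0$ by~\eqref{eq:Xperp}.
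Taking $l=j+2$, we find $\|E_D(u_j^k)\|_2^2\le\Gamma_{j+1}(u_j^k)$.
The left hand side of~\eqref{eq:sigma} is therefore at most $1/p_j+\delta_{j+1}^2/2\le\delta_j^2$.

\smallskip
{\em Part (a).}
Let $A$ be amenable, with $D\subseteq A\subseteq P$.
We first show that
\begin{equation}\label{eq:pp}
\|E_A(x)\|_2^2\le2\|x\|^2(L_j-1)^{-1/2}\qquad(x\in P_j\ominus F_j).
\end{equation}
We use the notation of step $j$, and write $L=L_j$. For $0<k<L$, consider the unitary
\[
d_k=WT^{kL}W^*=\sum_aT^{kL}r_a\otimes g_{a+k}g_a^*\in D,
\]
where $a+k$ is read modulo $L$.
Thus $d_k\in F_j\otimes S_k$, where the spaces $S_k=\lspan\{g_{a+k}g_a^*\mid0\le a<L\}\subseteq C_j$ are mutually orthogonal.

In the amalgamated free product~\eqref{eq:Pj}, let $\Hc$ be the closed span of $F_j$ and the reduced words whose first letter is in $P_j\ominus F_j$.
Multiplication identifies $L^2(C_j)\otimes\Hc$ with $L^2(P_{j+1})$.
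Let $\Pi_k$ be the projection onto $S_k\otimes\Hc$. These projections are mutually orthogonal.
Since $F_j\Hc\subseteq\Hc$, the unitary $d_k$ maps $\Hc$ into the range of $\Pi_k$.
Hence $d_k^*$ maps the kernel of $\Pi_k$ into $\Hc^\perp$. Moreover, $x$ maps $\Hc^\perp$ into $\Hc$.
It follows that $y_k=d_kxd_k^*$ satisfies $(1-\Pi_k)y_k(1-\Pi_k)=0$, that is,
\[
y_k=\Pi_ky_k+(1-\Pi_k)y_k\Pi_k\,.
\]
As $k$ varies, the first summands have orthogonal ranges and the second summands have orthogonal supports. Therefore
\[
\Big\|\sum_ky_k\otimes\overline{y_k}\Big\|_{\min}\le2\sqrt{L-1}\,\|x\|^2.
\]
Since $A$ is amenable, its standard bimodule is continuous for the minimal tensor norm~\cite{Co76}. So
\[
\sum_k\|E_A(y_k)\|_2^2\le\Big\|\sum_kE_A(y_k)\otimes\overline{E_A(y_k)}\Big\|_{\min}\le\Big\|\sum_ky_k\otimes\overline{y_k}\Big\|_{\min}.
\]
As $d_k\in A$, the left hand side is $(L-1)\|E_A(x)\|_2^2$. This proves~\eqref{eq:pp}.

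Apply~\eqref{eq:pp} to $x=x_i-E_{F_j}(x_i)$ and let $j\to\infty$.
By~\eqref{eq:conv}, we get $E_A(x_i)=E_D(x_i)$ for all $i$. Hence $A=D$.

\smallskip
{\em The trace estimate.}
Let $\beta$ be the automorphism of $\Mcal$ that exchanges the two copies of $P$.
Let $\Nc=\Mcal\rtimes_\beta\Ints/2$, and let $s\in\Nc$ be the self--adjoint unitary implementing $\beta$.
Then $s$ commutes with $D$.
We identify $P$ with its first copy in $\Mcal$. We also regard $\Nc$ as a subalgebra of $M_2(\Mcal)$, by
\[
x\mapsto\begin{pmatrix}x&0\\0&\beta(x)\end{pmatrix},\qquad s\mapsto\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
For $x\in P$, freeness over $D$ gives $\tau(x^*sxs)=\tau(x^*\beta(x))=\|E_D(x)\|_2^2$.
Since $u_j^{p_j}=1$, averaging over conjugation by the powers of $u_j$ is an orthogonal projection. So~\eqref{eq:sigma} gives
\begin{equation}\label{eq:sigma2}
\Big\|\frac1{p_j}\sum_ku_j^{-k}su_j^k\Big\|_2^2=\frac1{p_j}\sum_k\tau(u_j^{-k}su_j^ks)\le\delta_j^2\,.
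\end{equation}
Write $\Theta(\phi)=\tau(\phi(s)s)$.
By Lemma~\ref{lem:step}(i), for every $F_j$--bimodular completely bounded map $\phi:\Nc\to\Nc$,
\begin{equation}\label{eq:key}
|\Theta(\phi)-\Theta(\phi^{F_{j+1}})|\le4\delta_j\|\phi\|_\cb\,.
\end{equation}
Note that $\sum_{j\ge k}4\delta_j=2^{-k-1}$.

\smallskip
{\em Part (b).}
We first prove that $D\subseteq\Nc$ has relative property~(T).
Let $\phi$ be a member of a deformation of $\Nc$.
Let $\xi$ be the cyclic vector of the associated Hilbert bimodule, so that
$\langle x\xi y,\xi\rangle=\tau(\phi(x)y)$ and $\|\xi\|\le1$.
Fix $k$, and for $j\ge k$ define
\[
\phi_k=\phi^{F_k},\quad\phi_{j+1}=(\phi_j)^{F_{j+1}},\qquad\xi_k=[F_k]\xi,\quad\xi_{j+1}=[F_{j+1}]\xi_j\,.
\]
The formulas in Notation~\ref{not:av} give $\tau(\phi_j(x)y)=\langle x\xi_jy,\xi_j\rangle$ by induction. Hence, by~\eqref{eq:key},
\[
\|\xi_j\|^2\ge|\langle s\xi_js,\xi_j\rangle|=|\Theta(\phi_j)|\ge|\Theta(\phi_k)|-2^{-k-1}.
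\]
Lemma~\ref{lem:central} gives $\|\xi_{j+1}-[D_{j+1}]\xi_j\|\le\delta_j$.
Since $\xi_k=[D_k]\xi_k$ and the projections $[D_j]$ decrease, induction yields
\[
\|\xi_j-[D_j]\xi_k\|\le\sum_{i\ge k}\delta_i=2^{-k-3}.
\]
Along the deformation, we have $\Theta(\phi_k)\to1$. Also $\|\xi_k\|^2=\int\tau(\phi(u)u^*)\,du\to1$, so $\|\xi-\xi_k\|\to0$.
Since $[D_j]\to[D]$ strongly, it follows that, along the deformation,
\[
\liminf\|[D]\xi\|\ge(1-2^{-k-1})^{1/2}-2^{-k-3}.
\]
As $k$ was arbitrary, $\|[D]\xi\|\to1$.
For every unitary $d\in D$,
\[
\|\phi(d)-d\|_2^2\le2-2\operatorname{Re}\tau(\phi(d)d^*)=2-2\operatorname{Re}\langle d\xi d^*,\xi\rangle\le4-4\|[D]\xi\|^2.
\]
So the deformation converges uniformly on the unitaries of $D$.

Now let $\phi$ run through a deformation of $\Mcal$.
The maps $\tilde\phi=E_\Nc\circ(\id_{M_2}\otimes\phi)$, restricted to $\Nc$, form a deformation of $\Nc$, and
$\tau(\tilde\phi(d)d^*)=\tau(\phi(d)d^*)$ for $d\in D$.
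Thus $\tau(\phi(d)d^*)\to1$ uniformly over the unitaries of $D$, which proves~(b).

\smallskip
{\em Part (c).}
Since $\Nc\subseteq M_2(\Mcal)$, it is enough to show that $\Nc$ does not have the W$^*$OAP.
For a completely bounded map $\phi$ on $\Nc$, define $\phi_j$ as above with $k=1$, and put $\Theta_j(\phi)=\Theta(\phi_j)$.
By the matrix unit formula in Notation~\ref{not:av}, $\Theta_j$ is given by an element of the algebraic tensor product $\Nc\otimes\Nc_*$.
The dual of the operator space projective tensor product $\Nc\mathbin{\widehat\otimes}\Nc_*$ is the space of completely bounded
maps on $\Nc$~\cite[\S7.1]{ER00}.
So by~\eqref{eq:key}, $\Theta_{j+1}-\Theta_j$ has projective norm at most $4\delta_j$.
By the definition of that norm, there are a contraction $a_j$ in some $M_{l_j}(\Nc)$ and a normal functional $\rho_j$ on $M_{l_j}(\Nc)$, with
$\|\rho_j\|\le5\delta_j$, such that
\[
\Theta_{j+1}(\phi)-\Theta_j(\phi)=\rho_j\big((\phi\otimes\id)(a_j)\big).
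\]
We can write $\Theta_1$ in the same form. Taking direct sums, we find $a\in\Nc\vt B(\ell^2)$ and a normal functional $\rho$ such that
\[
\Theta_\infty(\phi):=\lim_j\Theta_j(\phi)=\rho\big((\phi\otimes\id)(a)\big)
\]
for all normal completely bounded $\phi$.

Clearly $\Theta_\infty(\id)=1$. To finish, we show that $\Theta_\infty$ vanishes on every rank one map $\phi=\theta(\cdot)y$.
We have
\[
\Theta_j(\phi)=\int\theta(UsV)\,\tau(U^*yV^*s),
\]
where $U=U_1\cdots U_j$ and $V=V_j\cdots V_1$, and the $U_i,V_i\in F_i$ are independent Haar distributed unitaries.
For $c\in\Nc$ we have $\int|\tau(U_j^*c)|^2\,dU_j=\|E_{F_j}(c)\|_2^2/\dim F_j$.
Integrating over $U_j$ first, we get
\[
|\Theta_j(\phi)|\le\|\theta\|\,\|y\|\,(\dim F_j)^{-1/2}\to0.
\]
This proves~(c).

\smallskip
{\em Part (d).}
Let $\Qc$ be a II$_1$--factor with separable predual, and let $\Omega$ be the set of $\eps$ such that $\Mcal^\eps$ embeds in $\Qc$.
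For $\eps\in\Omega$, choose a trace--preserving embedding $\iota_\eps:\Nc^\eps\to M_2(\Qc)$.
The matrix algebra $F_1$ does not depend on $\eps$. After conjugating by unitaries, we may assume that all the $\iota_\eps$ agree on $F_1$.

Let $\eps\ne\eps'$ belong to $\Omega$, and let $j$ be the first index at which they differ.
Let $s\in\Nc^\eps$ and $s'\in\Nc^{\eps'}$ be the unitaries implementing the flips. The map
\[
\phi=\iota_{\eps'}^{-1}\circ E_{\iota_{\eps'}(\Nc^{\eps'})}\circ\iota_\eps:\Nc^\eps\to\Nc^{\eps'}
\]
is completely contractive and $F_1$--bimodular.
Both algebras contain $P$. The two constructions make the same choices at steps $1,\ldots,j$, except for the sign at step $j$.
Apply Lemma~\ref{lem:step}(i) to the successive averages of $\phi$ at steps $1,\ldots,j-1$, and then Lemma~\ref{lem:step}(ii) at step $j$.
Using~\eqref{eq:sigma2} for $\eps'$, we get
\[
|\tau(\iota_\eps(s)\iota_{\eps'}(s'))|=|\tau(\phi(s)s')|\le\sum_{i=1}^j4\delta_i\le\frac14\,.
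\]
Hence $\|\iota_\eps(s)-\iota_{\eps'}(s')\|_2>1$.
Since $L^2(M_2(\Qc))$ is separable, $\Omega$ is countable.
\end{proof}

\section{Known results and coarse subalgebras}
\label{sec:old}

We collect here the results from the literature that are needed for the application.
A subalgebra $D\subseteq P$ is {\em coarse} if the $D$--bimodule $L^2(P)\ominus L^2(D)$ is contained in a multiple
of $L^2(D)\otimes L^2(D)$. Coarse subalgebras are mixing (see~\cite[\S1]{Io15}).
The following theorem of Hayes, Jekel and Kunnawalkam Elayavalli rests on the solution of the Peterson--Thom conjecture.

\begin{thm}[\cite{HJK}]\label{thm:HJK}
Every maximal amenable subalgebra of a free group factor is coarse.
\end{thm}

We also use the following facts about tracial algebras.
\begin{enumerate}[(i)]
\item Let $D$ be amenable and mixing in both $A$ and $B$. If $A$ and $B$ are strongly solid, then so is $A*_DB$ \cite[Theorem~1.8]{Io15}.
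If $A$ and $B$ are biexact, then so is $A*_DB$ \cite[\S3]{KY}.
Free group factors are strongly solid~\cite{OP10} and biexact~\cite{DP}.
\item If $D$ is amenable and $A$ and $B$ are Connes embeddable, then so is $A*_DB$ \cite{BDJ08}.
\item An amenable subalgebra of $A*B$ that has diffuse intersection with $A$ is contained in $A$ \cite{BH18}.
\item If $\Mcal$ is a II$_1$--factor, $D\subseteq\Mcal$ has relative property~(T) and $D'\cap\Mcal\subseteq D$, then the fundamental group
of $\Mcal$ is countable \cite[Theorem~A.1]{NPS07}.
\item If $A$ is a finite or countable direct sum of copies of $L(\Fb_\infty)$, with any faithful normal tracial state,
then $A*L(\Fb_\infty)\cong L(\Fb_\infty)$; see~\cite{D93} and \cite[Proposition~4.1]{D11}.
\end{enumerate}

\begin{prop}\label{prop:old}
Let $D$ be a diffuse maximal amenable subalgebra of $P=L(\Fb_\infty)$ and let $\Mcal=P*_DP$.
Then $\Mcal$ is a strongly solid, biexact, Connes embeddable II$_1$--factor, and $D'\cap\Mcal\subseteq D$.
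\end{prop}
\begin{proof}
The $D$--bimodule $L^2(\Mcal)\ominus L^2(D)$ is a direct sum of positive relative tensor powers of $L^2(P)\ominus L^2(D)$.
By Theorem~\ref{thm:HJK}, it is contained in a multiple of $L^2(D)\otimes L^2(D)$.
As $D$ is diffuse, it has no nonzero central vectors. So $D'\cap\Mcal\subseteq D$.
In particular, the center of $\Mcal$ lies in the center of $P$, which is $\Cpx$.
The other assertions follow from Theorem~\ref{thm:HJK} and facts (i) and~(ii).
\end{proof}

\section{Amalgamated free products over arbitrary diffuse hyperfinite algebras}

Direct sums and one more free product carry Theorem~\ref{thm:main} over to every diffuse hyperfinite amalgam.

\begin{thm}\label{thm:general}
Let $D$ be a diffuse hyperfinite tracial algebra.
There are trace--preserving embeddings of $D$ onto maximal amenable subalgebras $D^\eps\subseteq L(\Fb_\infty)$, for $\eps\in\{1,-1\}^\Nats$,
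such that the algebras
\[
\Mcal^\eps=L(\Fb_\infty)*_{D^\eps}L(\Fb_\infty)
\]
have the following properties.
\begin{enumerate}[(a)]
\item $\Mcal^\eps$ is a strongly solid, biexact, Connes embeddable II$_1$--factor.
\item $D^\eps\subseteq\Mcal^\eps$ has relative property~(T), and the fundamental group of $\Mcal^\eps$ is countable.
\item $\Mcal^\eps$ has neither the Haagerup property nor the W$^*$OAP. In particular, it does not embed into a free group factor.
\item For each II$_1$--factor $\Qc$ with separable predual, there are at most countably many $\eps$ such that $\Mcal^\eps$ embeds into an amplification of $\Qc$.
In particular, the $\Mcal^\eps$ fall into continuum many stable isomorphism classes.
\end{enumerate}
\end{thm}
\begin{proof}
By the structure theory of finite hyperfinite algebras, there are at most countably many nonzero central projections $z_1,z_2,\ldots$ in $D$, with sum $1$,
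such that each $z_kD$ with its normalized trace is one of the algebras listed in Theorem~\ref{thm:main}.
Given $\eps$, embed $z_kD$ into a copy $A_k$ of $L(\Fb_\infty)$ by that theorem.
Let $A=\bigoplus_kA_k$, where $A_k$ has weight $\tau(z_k)$, and let $P=A*L(\Fb_\infty)$.
By fact~(v) of Section~\ref{sec:old}, $P\cong L(\Fb_\infty)$.
Let $D^\eps$ be the image of $D$ in $A\subseteq P$. As before, we omit $\eps$ while it is fixed.

By fact~(iii), an amenable algebra between $D$ and $P$ lies in $A$.
It contains the $z_k$, so it equals $D$ by Theorem~\ref{thm:main}(a).
Thus $D$ is maximal amenable in $P$, and~(a) follows from Proposition~\ref{prop:old}.
The two copies of $A$ in $\Mcal$ generate
\[
A*_DA=\bigoplus_k\Mcal_k\,,\qquad\Mcal_k=A_k*_{z_kD}A_k\subseteq z_k\Mcal z_k\,.
\]

Let $\phi$ run through a deformation of $\Mcal$.
The maps $x\mapsto E_{\Mcal_k}(z_k\phi(x)z_k)$ form a deformation of $\Mcal_k$.
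By Theorem~\ref{thm:main}(b), we have $\tau(\phi(z_kd)(z_kd)^*)\to\tau(z_k)$ uniformly over the unitaries $d\in D$.
Each $\phi$ is a contraction for $\|\cdot\|_2$, so $\|\phi(z_kd)-z_kd\|_2\to0$ uniformly in $d$. For every $l$,
\[
\|\phi(d)-d\|_2\le\sum_{k\le l}\|\phi(z_kd)-z_kd\|_2+2\Big(\sum_{k>l}\tau(z_k)\Big)^{1/2}.
\]
Hence $D\subseteq\Mcal$ has relative property~(T).
Proposition~\ref{prop:old} and fact~(iv) give the rest of~(b).

A diffuse algebra contains a sequence of unitaries tending weakly to $0$.
A deformation consisting of maps that are compact on $L^2(\Mcal)$ cannot converge uniformly on such a sequence. So $\Mcal$ does not have the Haagerup property.
By Theorem~\ref{thm:main}(c), $\Mcal_1$ does not have the W$^*$OAP, and therefore neither does $\Mcal$.
Subalgebras of free group factors have both properties, so~(c) is proved.

Finally, suppose $\Mcal^\eps$ embeds in $\Qc^t$. Then $\Mcal^\eps_1$ embeds in $\Qc^{t\tau(z_1)}$, and hence in
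$\Qc^{t\tau(z_1)}\vt R\cong\Qc\vt R$.
By Theorem~\ref{thm:main}(d), this happens for at most countably many $\eps$.
\end{proof}

\begin{remark}
No such examples exist when $D$ is atomic.
In that case any two trace--preserving embeddings of $D$ into $L(\Fb_\infty)$ are unitarily conjugate, and $D*L(\Fb_\infty)\cong L(\Fb_\infty)$ by~\cite{D93}.
So $D$ has a free complement isomorphic to $L(\Fb_\infty)$, and the double is $L(\Fb_\infty)$.
More generally, if $P=D*N$, then $P*_DP=P*N$ embeds in $P*P$. The subalgebras of Theorem~\ref{thm:general} therefore have no free complement.

The second copy of $P$ can also be replaced by a hyperfinite algebra.
Suppose $B\supseteq D$ contains a self--adjoint unitary $s\in D'\cap B$ with $E_D(s)=0$, as when $B=D\otimes\Cpx^2$ or $B=D\vt R$.
Then $P$ and $sPs$ are free over $D$ in $P*_DB$, so $P*_DB$ contains the double.
For $D=D^\eps$, it follows that $D$ has relative property~(T) in $P*_DB$, and that $P*_DB$ does not have the W$^*$OAP.

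We have not characterized the embeddings for which $P*_DP$ is a free group factor.
Theorem~\ref{thm:general} shows that the criterion of~\cite{GW} for cyclic amalgams of groups does not extend to them:
maximal amenability and coarseness of $D$, together with strong solidity and biexactness of the double, are not sufficient.
\end{remark}

\end{document}
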